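# Analytic regularity up to the boundary for quasilinear symmetric hyperbolic systems with maximally dissipative boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quasilinear symmetric hyperbolic systems on a bounded domain with a maximally dissipative boundary condition. The boundary may be characteristic, and the boundary matrix need not have constant rank. We show that if the boundary and all data are real analytic, then every smooth solution is analytic up to the boundary during its whole lifespan. The underlying estimate also yields local existence of smooth solutions and a continuation criterion in $C^2$. The results apply to the compressible Euler equations with a solid wall or with suction through an arbitrary part of the wall.

## 1 Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded domain with smooth boundary $\Gamma$ and outer unit normal $\nu$. We study the mixed problem

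$$
\begin{aligned}
A_0(t,\mathbf x,u)\partial_tu+\sum_{i=1}^dA_i(t,\mathbf x,u)\partial_iu&=F(t,\mathbf x,u)&&\text{in }(0,T)\times\Omega,\\
B(t,\mathbf x)u&=g(t,\mathbf x)&&\text{on }(0,T)\times\Gamma,
\end{aligned}\tag{1.1}
$$

with $u(0)=u_0$. The unknown takes values in $\mathbb R^n$, the matrices $A_i$ are symmetric, and $A_0$ is positive definite. The boundary condition is maximally dissipative for the boundary matrix $A_\nu:=\sum_i\nu_iA_i$, see Definition 2.1. The boundary is called characteristic where $A_\nu$ is singular. This is the case at a solid wall in gas dynamics and in magnetohydrodynamics (MHD).

Away from boundaries, Alinhac and Métivier [1] proved that smooth solutions of analytic hyperbolic systems with analytic data remain analytic. For the *incompressible* Euler equations, analyticity persists up to the boundary [2, 11, 13]. For hyperbolic equations, Godin [8] proved the analytic regularity of uniformly stable shock fronts, which are noncharacteristic. Analytic compressible flows in exterior domains were constructed for short times in [10]. To our knowledge, persistence of analyticity up to a characteristic boundary has remained open, even for the compressible Euler equations at a solid wall. One obstacle is that a normal derivative generally costs two tangential ones [4, 14]. Because of this loss, no Gevrey class of index $s>1$ persists in general (Example 2.7).

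The classical existence theory for (1.1) assumes that $A_\nu$ has constant rank [6, 9, 12, 20, 22]. For variable rank there are results for linear problems in which the rank changes along a submanifold [18, 23], and for Euler flows in a rectangular cylinder [7].

The aim of this work is to prove a) that analyticity propagates up to the boundary, and b) that the quasilinear problem has smooth solutions which persist while they are bounded in $C^2$. Neither result needs a hypothesis on the rank of $A_\nu$.

We combine energy estimates, an algebraic recovery of normal derivatives from the equation, and an induction on the order. This scheme is classical for elliptic problems [16]; see [24, Sec. 7.1] for the algebraic step in the case of Maxwell's equations. Here it needs two further ingredients. First, with $x$ the distance to $\Gamma$, we count $x^{1/2}\partial_x$ as a derivative of order one, in place of the usual $x\partial_x$. The corresponding energy estimates produce a dissipation term in the interior. Second, we split the tangential derivatives of the boundary matrix as $M+M^T$, where $M$ is Lipschitz and controlled by this dissipation. The splitting builds on the Lipschitz continuity of square roots of nonnegative matrices [19].

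Section 2 states the main results. Section 3 introduces the local problem and the norms, and Section 4 proves the energy estimate. Section 5 derives bounds of finite order and analytic bounds, from which the main results follow in Section 6. The proofs of four technical lemmas are postponed to Appendix A.

## 2 General notation and main results

The coefficients $A_i,F$ are smooth on an open set $\mathcal O\subset\mathbb R\times\mathbb R^d\times\mathbb R^n$, which is understood to contain the graph of every solution. The data $B,g$ are smooth on $\mathbb R\times\Gamma$, and $B$ is an $n'\times n$ matrix of rank $n'$. *Smooth* and *analytic* always mean up to the boundary, and $C^k$ norms include time derivatives. The *analytic case* is the one in which $\Gamma,A_i,F,B,g$ are real analytic.

We call $u_0\in C^\infty(\overline\Omega)$ *compatible* if the formal solution of the differential equation with initial value $u_0$ satisfies the boundary condition to all orders at $t=0$. This is necessary for a smooth solution to exist.

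**Definition 2.1.** Let $(t,\mathbf x,w)\in\mathcal O$ with $\mathbf x\in\Gamma$. Condition (D) holds at $(t,\mathbf x,w)$ if the form $\langle A_\nu(t,\mathbf x,w)\xi,\xi\rangle$ is nonnegative on $\ker B(t,\mathbf x)$ and on no larger subspace.

Equivalently, the form is nonnegative on $\ker B$ and $A_\nu$ has exactly $n'$ negative eigenvalues. The other eigenvalues may vanish on arbitrary sets. Problems in which the number of boundary conditions changes along a component of $\Gamma$ are not considered.

The first main result concerns analyticity.

**Theorem 2.2.** *In the analytic case, let $u$ be a smooth solution of (1.1) such that (D) holds at its boundary values.*

*(a) Suppose $u$ is defined near $p\in\mathbb R\times\overline\Omega$. Let $\varphi$ be smooth with $\varphi(p)=0$, and let $\partial_t\varphi\,A_0+\sum_i\partial_i\varphi\,A_i$ be positive definite at $(p,u(p))$. If $p\in\mathbb R\times\Gamma$, suppose that $d\varphi(p)$ is not a multiple of $(0,\nu)$. If $u$ is analytic in $\{\varphi<0\}$ near $p$, then it is analytic at $p$.*

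*(b) If $u$ is defined on $[0,T)\times\overline\Omega$ and $u_0$ is analytic on $\overline\Omega$, then $u$ is analytic on $[0,T)\times\overline\Omega$.*

The second main result provides the solutions.

**Theorem 2.3.** *Suppose that (D) holds at all $(t,\mathbf x,w)\in\mathcal O$ with $\mathbf x\in\Gamma$ and $Bw=g$. For every compatible $u_0$, problem (1.1) has a maximal smooth solution on some interval $[0,T^*)$, and it is unique among $C^1$ solutions. If $T^*<\infty$, then its graph leaves every compact subset of $\mathcal O$, or its $C^2$ norm is unbounded.*

**Corollary 2.4.** *In the analytic case of Theorem 2.3, let $u_0$ be analytic and compatible. Then every solution in $C^2([0,T]\times\overline\Omega)$ is analytic.*

Our main example is the compressible Euler system

$$
D_tp+\rho c^2\operatorname{div}v=0,\qquad \rho D_tv+\nabla p=0,\qquad D_t\mathsf s=0,\qquad v\cdot\nu=g\ \text{ on }\Gamma,\tag{2.1}
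$$

where $D_t=\partial_t+v\cdot\nabla$, and $\rho,c$ are positive smooth functions of $(p,\mathsf s)$.

**Corollary 2.5.** *Let $g\ge0$ be any smooth function on $\mathbb R\times\Gamma$. Then Theorems 2.2 and 2.3 and Corollary 2.4 apply to (2.1), with $\mathcal O$ the set of states for which $g<c$ on the boundary.*

Theorem 2.2 also covers ideal compressible MHD with $v\cdot\nu=H\cdot\nu=0$. Along such a solution the boundary form is $2(\dot p+H\cdot\dot H)\,\dot v\cdot\nu$, so (D) holds for the condition $v\cdot\nu=0$.

**Remark 2.6.** For $g=0$, every analytic domain carries many compatible analytic data. Isentropic potential flow near a state of rest with $c=1$ solves $\phi_{tt}-\Delta\phi=\mathcal Q(\partial\phi,\partial^2\phi)$, where $\mathcal Q$ is analytic and vanishes to second order at zero. Let $\phi_1$ be a real finite sum of Neumann modes of the linear wave equation. Put $t=is$, and take an even cutoff $0\le\chi(s)\le1$ supported in $(-1,1)$ and equal to one near $0$. For small $\varepsilon$, the implicit function theorem in $C^{2,1/2}((\mathbb R/4\mathbb Z)\times\overline\Omega;\mathbb C)$ solves

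$$(-\partial_s^2-\Delta+1-\chi)\psi=\chi\,\mathcal Q[\varepsilon\phi_1+\psi],\qquad\partial_\nu\psi=0,$$

with $\psi=O(\varepsilon^2)$. Uniqueness gives $\psi(-s)=\overline{\psi(s)}$. Near $s=0$ the problem is elliptic and analytic, so $\psi$ is analytic there [15, Sec. 6.8]. Hence $\varepsilon\phi_1+\psi$ continues to a real analytic flow for small real $t$.

**Example 2.7.** On the half-plane $x>0$ consider the following variant of the examples in [14]:

$$w_t+v_y=0,\qquad v_t+v_x+w_y=0,\qquad \zeta_t-\zeta_x=0,\qquad v=\zeta\ \text{ at }x=0 .$$

Condition (D) holds. Let $s>1$ and take the data $w=v=0$, $\zeta=\chi(x)\theta(y)$. Here $\chi,\theta\in G^s$ are compactly supported, $\operatorname{supp}\chi\subset(0,1)$, $\int\chi=1$, and $\theta$ lies in no smaller Gevrey class.

The traces $w_m:=\partial_x^mw|_{x=0}$ satisfy $\partial_tw_{m+1}=(\partial_y^2-\partial_t^2)w_m$, and $w_0=-\theta'$ for $t\geq1$. So for $t\ge1$, $w_m$ is a polynomial in $t$ with leading term $-\theta^{(2m+1)}t^m/m!$. Chebyshev's bound for monic polynomials gives $\sup_{1\le t\le2}|w_m|\ge4^{-m}|\theta^{(2m+1)}|/m!$. Thus $w$ is not in $G^{s'}$ for any $s'<2s-1$.

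## 3 The local problem and weighted derivatives

### 3.1 Flattening the boundary

Near a boundary point we use coordinates $z=(y,x)$, $y=(y_0,\dots,y_{d-1})$, in which the domain is $\{x>0\}$ and the coefficient of $\partial_0$ is positive definite. In Sections 3–5 we write $t:=y_0$.

Substitute $u=\Xi(z)\tilde u+u_g(z)$, with $\Xi$ invertible and $Bu_g=g$, and multiply the system by $\Xi^T$. For a suitable $\Xi$ the boundary condition becomes $\tilde u\in\mathcal N$ with a fixed subspace $\mathcal N$. Symmetry, (D) and analyticity are preserved. Dropping the tilde, we obtain

$$Lu:=\sum_{i=0}^{d-1}a_i\partial_iu-q\,\partial_xu=f,\qquad u|_{x=0}\in\mathcal N.\tag{3.1}$$

Here $a_i,q,f$ have the form $\Phi(z,u(z))$, and their derivatives always mean total derivatives. The boundary matrix is $q_0(y):=q(y,0)$. Let $P$ be the orthogonal projection onto $\mathcal N$ and $P^\perp:=I-P$.

The following lemma replaces the constant rank hypothesis. It is proved in Appendix A.

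**Lemma 3.1.** *Let $\mathfrak Q$ be a compact set of symmetric matrices for which $\mathcal N$ is maximal nonnegative. Let $O'\Subset O$ be open subsets of a Euclidean space, let $\mathbf q:O\to\mathfrak Q$ be smooth with finite $C^2$ norm, and put $\mathbf b:=P\mathbf qP+P^\perp\geq 0$. Then there are matrix functions $\mathbf M_\mu\in W^{1,\infty}(O')$ with norm at most $C$ such that on $O'$*

$$\langle\mathbf q\xi,\xi\rangle\ge C^{-1}\langle\mathbf b\xi,\xi\rangle-C|\mathbf q\xi|^2,\qquad\partial_\mu\mathbf q=\mathbf M_\mu+\mathbf M_\mu^T,\qquad|\mathbf M_\mu\xi|^2\le C\langle\mathbf b\xi,\xi\rangle .$$

*The constant depends only on $\mathfrak Q,O,O'$ and the $C^2$ norm of $\mathbf q$.*

Fix $0<\delta,r\le1$ and $0\le T_1\le\delta$. For $0\le T\le T_1$ let

$$Q_T:=(-\delta,T)\times(-r,r)^{d-1}\times(0,r).$$

Let $\Sigma$ be the union of $\overline{Q_0}$ and the faces $|y_i|=r$ $(i\ge1)$ and $x=r$ of $\overline{Q_{T_1}}$. In the applications, $u$ is already known to be regular on $\Sigma$.

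**Assumption 3.2.** The function $u$ is smooth on $\overline{Q_{T_1}}$ and solves (3.1), and $b:=Pq_0P+P^\perp\ge0$. There are $K\ge1$ and matrices $M_i(y)$ with $W^{1,\infty}$ norms at most $K$ such that $\|u\|_{C^2}\le K$, $a_0\ge K^{-1}$, and

$$\langle q_0\xi,\xi\rangle\ge K^{-1}\langle b\xi,\xi\rangle-K|q_0\xi|^2,\tag{3.2}$$

$$\partial_iq_0=M_i+M_i^T,\qquad|M_i\xi|^2\le K\langle b\xi,\xi\rangle .\tag{3.3}$$

This assumption is in force until the end of Section 5. Constants $C$ depend only on $d,n,\delta,r,K$ and on bounds for the functions $\Phi$. They do not depend on $T$, $T_1$ or the order of differentiation. Constants $C_k$ may depend on $k$.

At interior points we use the same notation without the variable $x$, so that $y$ comprises all variables. All statements and proofs below remain valid there, with the terms involving $x$ or $q$ deleted.

### 3.2 Weighted derivatives and norms

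For $\beta=(\alpha,j,m)\in\mathbb N_0^d\times\mathbb N_0\times\mathbb N_0$ define

$$D^\beta u:=x^{j/2}\partial_y^\alpha\partial_x^{j+m}u,\qquad l=|\beta|:=|\alpha|+j+m,\qquad\langle\beta\rangle:=l+m,\qquad N_\beta:=\sqrt{l!\,j!\,(l-j)!}\,.$$

We call $\langle\beta\rangle$ the *weight*. The unit multiindices are $e_0,\dots,e_{d-1}$, then $e_c$ (for $j$) and $e_x$ (for $m$). Since

$$D^\beta u(y,x)=\partial_h^\beta\,u(y+h',x+x^{1/2}h_c+h_x)\big|_{h=0},$$

the $D^\beta$ obey the ordinary Leibniz and chain rules. Applying $D^\beta$ to (3.1) gives

$$\sum_ia_iD^{\beta+e_i}u-qD^{\beta+e_x}u=\sum_i\alpha_i(\partial_iq)D^{\beta-e_i+e_x}u+R_\beta,\tag{3.4}$$

where

$$
\begin{aligned}R_\beta:={}&j(\partial_xq)D^\beta u+D^\beta f-\sum_i\sum_{0\ne\gamma\le\beta}\binom\beta\gamma D^\gamma a_i\,D^{\beta-\gamma+e_i}u\\&+\sum_{\gamma\le\beta,\ \langle\gamma\rangle\ge2}\binom\beta\gamma D^\gamma q\,D^{\beta-\gamma+e_x}u .\end{aligned}\tag{3.5}
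$$

The remainder $R_\beta$ contains only derivatives of weight at most $\langle\beta\rangle$. The sum on the right of (3.4) has weight $\langle\beta\rangle+1$ and is the main difficulty.

Put $\tau:=T-t$ and $\|V\|_T^2:=\int_{Q_T}\tau^2|V|^2$. For even $k\ge2$, let $I_k$ be the set of all $\beta$ with $\langle\beta\rangle\le k$ and $(|\alpha|,j)\ne(1,0)$. Define

$$h_k:=1+\max_{|\kappa|\le k}\frac{2^{|\kappa|}}{|\kappa|!}\sup_\Sigma|\partial_z^\kappa u|,$$

$$X_k(T):=\max\Big\{h_k,\ \max_{\beta\in I_k}\frac{\|D^\beta u\|_T}{N_\beta}\Big\},\qquad Y_k(T):=\max_{\langle\beta\rangle\le k}\frac{\|R_\beta\|_T}{(|\beta|+1)N_\beta}.$$

For odd $w$ we set $X_w:=X_{w+1}$. Since $N_\beta\ge2^{-l}l!$, all derivatives of $u$ of order $l$ or $l-1$ are bounded on $\Sigma$ by $2N_\beta h_k$ when $l\le k$.

The next two lemmas are proved in Appendix A.

**Lemma 3.3.** *Let $0\le s\le T_1$, $Z\in\{\partial_0,\dots,\partial_{d-1}\}$ and $\kappa\ge1$. Let $V$ be smooth on $\overline{Q_s}$ and let $\Psi=\Psi(y)$ be a bounded measurable matrix. With norms in $L^2(Q_s)$,*

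$$\|ZV\|^2\le C(\kappa^2\|V\|^2+\kappa^{-2}\|Z^2V\|^2),\tag{3.6}$$

$$\int_{x=0}|ZV|^2\,dy\le C(\kappa\|V\|^2+\kappa\|\partial_xV\|^2+\kappa^{-1}\|Z^2V\|^2),\tag{3.7}$$

$$\Big|\int_{Q_s}\langle\Psi\partial_xZV,ZV\rangle\Big|\le C\|\Psi\|_\infty(\|V\|^2+\|\partial_xV\|^2+\|Z^2V\|^2).\tag{3.8}$$

The weight $\tau^2$ equals $2\int_0^T(T-s)\mathbf 1_{Q_s}\,ds$ plus a bounded nonnegative function of $t$ supported in $\overline{Q_0}$. Hence these inequalities also hold with the weight $\tau^2$, provided we add a multiple of their right-hand sides at $s=0$. When $V$ is a derivative of $u$, the added terms are controlled by $h_k\le X_k$. We use this without further comment.

In particular, (3.6) with $V=\partial_x^mu$ and $\kappa=m+1$ covers the indices missing from $I_k$. Since $k$ is even, we get

$$\|D^\beta u\|_T\le CN_\beta X_k(T)\qquad\text{for all }\langle\beta\rangle\le k.\tag{3.9}$$

**Lemma 3.4.** *Let $\mathbf u:=(z,u)$ and $E_w(T):=\max_{\langle\gamma\rangle=w}\sup_{Q_T}|D^\gamma\mathbf u|/N_\gamma$. There is an integer $\sigma=\sigma(d)$ such that $E_w\le Cw^\sigma X_{w+\sigma}$ for all $w\ge1$.*

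## 4 The energy estimate

Both main results rest on the following inequality, whose constant does not depend on $k$.

**Proposition 4.1.** *For even $k\ge2$ and $0\le T\le T_1$,*

$$X_k(T)^2\le Ch_k^2+Ck\int_0^T\big(X_k(s)^2+Y_k(s)^2\big)\,ds .$$

Throughout this section, $\beta=(\alpha,j,m)\in I_k$, $l=|\beta|$, and

$$G^2:=k(X_k^2+Y_k^2),\qquad U:=\partial_y^\alpha\partial_x^{j+m}u,\qquad U_i:=\partial_y^{\alpha-e_i}\partial_x^{j+m}u\quad(\alpha_i\ge1).$$

Let $d\sigma_j:=jx^{j-1}dx$ for $j\ge1$, and let $d\sigma_0$ be the Dirac mass at $x=0$. In both cases

$$\int_0^rx^j\partial_xV\,dx=r^jV(r)-\int V\,d\sigma_j .$$

We define

$$[V]^2:=\int\tau^2|V|^2\,d\sigma_j\,dy,\qquad\Delta_\beta:=\int\tau^2\langle bU,U\rangle\,d\sigma_j\,dy,\qquad\Delta:=\max_{\beta\in I_k}\frac{\Delta_\beta}{N_\beta^2}.$$

### 4.1 Auxiliary estimates for boundary terms

**Lemma 4.2.** *We have $\alpha_i[U_i]\le CN_\beta G$. If $j+m\ge1$, then also $[qU]\le CN_\beta G$.*

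*Proof.* For $j+m\ge1$ put $W:=\partial_y^\alpha\partial_x^{j+m-1}u$ and define $R'$ by

$$qU=\sum_ia_i\partial_iW-\sum_i\alpha_i(\partial_iq)U_i-R' .$$

It suffices to bound $\alpha_i[U_i]$, $[\partial_iW]$ and $[R']$.

**Case 1: $j\ge1$.** By (3.4), $x^{(j-1)/2}R'=R_{\beta-e_c}$. The indices $\beta-e_i-e_c+e_x$ and $\beta+e_i-e_c$ have weight $\langle\beta\rangle$. So (3.9) and the definition of $N_\beta$ give

$$
\begin{aligned}
\alpha_i^2[U_i]^2&=\alpha_i^2\,j\,\|D^{\beta-e_i-e_c+e_x}u\|_T^2\le C\alpha_i^2l^{-1}N_\beta^2X_k^2,\\
[\partial_iW]^2&=j\,\|D^{\beta+e_i-e_c}u\|_T^2\le C(l-j+1)N_\beta^2X_k^2,\\
[R']^2&=j\,\|R_{\beta-e_c}\|_T^2\le l\,N_\beta^2Y_k^2 .
\end{aligned}
$$

**Case 2: $j=0$.** Now $N_\beta=l!$. If $\alpha_i\ge1$, then $|\alpha|\ge2$ because $\beta\in I_k$. Thus $U_i=ZV$ with a derivative $V$ of $u$ of order $l-2$. The derivatives $\partial_xV,Z^2V,\partial_xW,\partial_i^2W$ all have weight $\langle\beta\rangle$. By (3.7) with $\kappa=l$,

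$$[U_i]^2\le Cl^{-1}\,l!^2X_k^2,\qquad[\partial_iW]^2\le Cl\,l!^2X_k^2 .$$

Moreover, $R'=R_{\beta-e_x}$ and

$$\partial_xR'=R_\beta+\sum_i(\partial_xa_i)\partial_iW-(\partial_xq)U-\sum_i\alpha_i(\partial_x\partial_iq)U_i .$$

Hence $\|R'\|_T\le l!\,Y_k$ and $\|\partial_xR'\|_T\le(l+1)!\,Y_k+Cl!\,X_k$. The trace inequality $[R']^2\le C(l\|R'\|_T^2+l^{-1}\|\partial_xR'\|_T^2)$ completes the proof. ∎

### 4.2 The commutator estimate

**Lemma 4.3.** *If $\alpha_i\ge1$, then*

$$\alpha_i\Big|\int_{Q_T}\tau^2x^j\langle(\partial_iq)\partial_xU_i,U\rangle\Big|\le CN_\beta^2(G^2+G\Delta^{1/2}).$$

*Proof.* The index $\beta':=\beta-e_i+e_c$ lies in $I_k$, and

$$D^{\beta'}u=x^{(j+1)/2}\partial_xU_i,\qquad N_{\beta'}^2=\frac{j+1}{l-j}N_\beta^2,\qquad\alpha_i\le l-j .$$

Write $M:=M_i$. By (3.3),

$$\alpha_i\|x^{j/2}M\partial_xU_i\|_T^2\le\frac{K\alpha_i}{j+1}\Delta_{\beta'}\le KN_\beta^2\Delta.\tag{4.1}$$

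We have $\partial_iq=M+M^T+O(x)$. The term $O(x)$ contributes at most

$$C\alpha_i\|D^{\beta'}u\|_T\|D^\beta u\|_T\le C\sqrt{\alpha_i(j+1)}\,N_\beta^2X_k^2\le CN_\beta^2G^2 .$$

By (4.1), the term $M$ contributes at most $CN_\beta^2G\Delta^{1/2}$. For the term $M^T$ we use that $U=\partial_iU_i$ and that $M$ is independent of $x$:

$$\langle M^T\partial_xU_i,U\rangle=\langle M\partial_xU_i,U\rangle+\partial_x\langle MU,U_i\rangle-\partial_i\langle M\partial_xU_i,U_i\rangle+\langle(\partial_iM)\partial_xU_i,U_i\rangle .$$

Multiply by $\alpha_i\tau^2x^j$ and integrate. All boundary terms on $\Sigma$ are bounded by $CkN_\beta^2h_k^2$. The first term on the right has just been estimated, and we treat the other three in turn.

The second term gives $-\alpha_i\int\tau^2\langle MU,U_i\rangle\,d\sigma_j\,dy$. By (3.3) and Lemma 4.2 this is bounded by $C\Delta_\beta^{1/2}\alpha_i[U_i]\le CN_\beta^2G\Delta^{1/2}$.

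The third term gives only boundary terms on $\Sigma$ if $i\ge1$. If $i=0$, it also gives a term bounded by

$$2\alpha_0\|x^{j/2}M\partial_xU_0\|_T\,\|x^{j/2}U_0\|_{L^2(Q_T)} .$$

Since $\partial_tU_0=U$, Hardy's inequality in $t$ bounds the last norm by $2\|D^\beta u\|_T+CN_\beta h_k$. Now (4.1) applies again.

For $j\ge1$, the fourth term is bounded by

$$C\|D^{\beta'}u\|_T\;j^{-1/2}\alpha_i[U_i]\le CN_\beta^2X_kG .$$

For $j=0$, write $U_i=ZV$ as in Lemma 4.2. Then (3.8) with $\Psi=\partial_iM$ gives the bound $C\alpha_i\,l!^2X_k^2$. ∎

### 4.3 Proof of Proposition 4.1

By (3.4), $LU=\sum_i\alpha_i(\partial_iq)\partial_xU_i+x^{-j/2}R_\beta$. Take the scalar product with $2\tau^2x^jU$ and integrate over $Q_T$. There is no boundary term at $t=T$. Using Lemma 4.3 and $\|R_\beta\|_T\|D^\beta u\|_T\le(l+1)N_\beta^2X_kY_k$, we obtain

$$2\int_{Q_T}\tau x^j\langle a_0U,U\rangle+\int\tau^2\langle qU,U\rangle\,d\sigma_j\,dy\le CN_\beta^2(G^2+G\Delta^{1/2}).$$

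The first term is at least $K^{-1}\partial_T\|D^\beta u\|_T^2$. If $j=m=0$, then $U\in\mathcal N$ on $x=0$, so the second term equals $\Delta_\beta$. Otherwise we use (3.2) and $q-q_0=O(x)$. They show that the second term is at least

$$K^{-1}\Delta_\beta-C[qU]^2-Cj\|D^\beta u\|_T^2 .$$

With Lemma 4.2 we find in all cases

$$\partial_T\|D^\beta u\|_T^2+\Delta_\beta\le CN_\beta^2(G^2+G\Delta^{1/2}).$$

Both terms on the left are nonnegative. Dividing by $N_\beta^2$ and maximizing over $I_k$ gives $\Delta\le CG^2$. Hence $\partial_T\|D^\beta u\|_T^2\le CN_\beta^2G^2$, and integration in $T$ proves the claim. ∎

## 5 Estimates on derivatives of all orders

For $\beta\ne0$, we expand $R_\beta-j(\partial_xq)D^\beta u$ by the chain rule

$$D^\gamma\Phi(\mathbf u)=\sum_{p\ge1}\frac1{p!}\sum_{\substack{\gamma_1+\dots+\gamma_p=\gamma\\\gamma_i\ne0}}\frac{\gamma!}{\gamma_1!\cdots\gamma_p!}\,\Phi^{(p)}(\mathbf u)(D^{\gamma_1}\mathbf u,\dots,D^{\gamma_p}\mathbf u).\tag{5.1}$$

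This gives a sum of products of derivatives of $\mathbf u$. By (3.5), the weights $w_i$ of the factors in each product satisfy

$$1\le w_i\le\langle\beta\rangle,\qquad\langle\beta\rangle\le\sum_iw_i\le\langle\beta\rangle+2.\tag{5.2}$$

### 5.1 Estimates of finite order

Put $S_k(s):=1+\sum_{\langle\gamma\rangle\le k}\|D^\gamma u\|_{L^2(Q_s)}$. The following inequality of Gagliardo–Nirenberg type is proved in Appendix A.

**Lemma 5.1.** *Let $k\ge4$ be even, $2<\langle\gamma\rangle\le k$ and $\theta:=(\langle\gamma\rangle-2)/(k-2)$. Then $\|D^\gamma u\|_{L^{2/\theta}(Q_s)}\le C_kS_k(s)^\theta$ for $0\le s\le T_1$.*

**Proposition 5.2.** *For even $k\ge4$ we have $X_k(T_1)\le C_kh_k$.*

*Proof.* Let $\langle\beta\rangle\le k$. Factors of weight at most two are bounded. By (5.2), $\sum_i(w_i-2)_+\le k-2$: this is clear if at most one $w_i$ exceeds two, and otherwise the sum is at most $k+2-4$. Hölder's inequality and Lemma 5.1 give $\|R_\beta\|_{L^2(Q_s)}\le C_kS_k(s)$.

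Passing to the weight $\tau^2$ and using (3.9), we get $Y_k\le C_kX_k$. Proposition 4.1 and Gronwall's lemma give the claim. ∎

### 5.2 Analytic estimates

We now suppose that the functions $\Phi$ are analytic, so that $|\Phi^{(p)}(\mathbf u)|\le C^{p+1}p!$.

**Lemma 5.3.** *For even $k\geq2$,*

$$Y_k\le CX_k+\sum_{p\ge1}C^p\sum X_{w_1}\prod_{i=2}^pw_i^2E_{w_i},\tag{5.3}$$

*where the inner sum runs over all tuples with $1\le w_i\le w_1\le k$ and $k\le\sum_iw_i\le k+2$.*

*Proof.* The terms $R_0=f$ and $j(\partial_xq)D^\beta u$ are covered by $CX_k$. By (3.5) and (5.1), the rest of $R_\beta$ is bounded by

$$\sum_pC^p\sum_{\gamma_1+\dots+\gamma_p=\beta}\frac{\beta!}{\gamma_1!\cdots\gamma_p!}\prod_i|D^{\gamma_i'}\mathbf u| .$$

Here $\gamma_i'=\gamma_i$ for $i<p$, the difference $\gamma_p'-\gamma_p$ is one of $0,e_0,\dots,e_{d-1},e_x$, and only terms satisfying (5.2) occur. Note that $N_{\gamma_p'}\le(l+1)N_{\gamma_p}$.

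Fix the lengths $l_i$ and the $e_c$-components $j_i$ of the $\gamma_i$. The corresponding multinomial coefficients sum to $j!\,(l-j)!/\prod_ij_i!\,(l_i-j_i)!$. Therefore, by Vandermonde's identity,

$$\sum\frac{\beta!}{\gamma_1!\cdots\gamma_p!}\,\frac{\prod_iN_{\gamma_i}}{N_\beta}=\bigg(\prod_i\binom{l_i}{j_i}\Big/\binom lj\bigg)^{1/2}\le1 .$$

We estimate a factor of largest weight in $\|\cdot\|_T$ and all others in $L^\infty$. For each of the others there are at most $4w_i^2$ pairs $(l_i,j_i)$, and these determine the remaining pair. After relabelling, this gives (5.3) with $\langle\beta\rangle$ in place of $k$. Since $X_w$ increases with $w$, we may raise $w_1$ by $k-\langle\beta\rangle$. ∎

**Proposition 5.4.** *If $u$ is analytic at every point of $\Sigma$, then it is analytic on $\overline{Q_{T_1}}$.*

*Proof.* By compactness, $h_k\le C_h^k$ for some $C_h$. Put $\omega:=\sigma+4$, $k_0:=\omega(\omega+2)$ and $\Lambda(T):=\Lambda_0e^{\lambda T}$ with $\Lambda_0,\lambda\ge1$. We prove by induction that

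$$X_k(T)\le K_0\,k^{-\omega}\Lambda(T)^{(k-\omega)_+}\qquad(k\text{ even},\ 0\le T\le T_1).\tag{5.4}$$

Choose $K_0\ge1$ so that $X_k(T_1)\le K_0k^{-\omega}$ for $k\le k_0$. Let $k>k_0$ and assume (5.4) for smaller even indices. The constants $C_1,C_2$ below depend on $K_0$, but not on $k,\Lambda_0,\lambda$.

**Step 1: The remainder.** For $w\le k-2$ we have $X_w\le K_0w^{-\omega}\Lambda^{(w+1-\omega)_+}$. For $i\ge2$ in (5.3) we have $w_i\le k/2+1$, so $w_i+\sigma\le k-2$. Lemma 3.4 then gives

$$w_i^2E_{w_i}\le CK_0\,w_i^{-2}\Lambda^{(w_i-3)_+}.$$

In the terms with $w_1\ge k-1$, the other weights sum to at most three. These terms are therefore bounded by a constant times $X_k$. In every other term, $\Lambda$ has the exponent

$$e=(w_1+1-\omega)_++\sum_{i\ge2}(w_i-3)_+\le\sum_i(w_i-1)\le k+2-p .$$

We claim that also $e\le k-\omega$. There are three cases.

- If $w_1+1<\omega$, then $p>k/\omega>\omega+2$, and the bound above suffices.
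- If $w_1+1\ge\omega$ and all other $w_i\le3$, then $e\le k-1-\omega$.
- Otherwise, $e\le(k+2)+1-\omega-3=k-\omega$.

Thus $e\le k-\omega-(p-\omega-2)_+$. Moreover, $w_1^{-\omega}\le(p/k)^\omega$, and $w_2,\dots,w_p$ leave at most three values for $w_1$. Summing over the $w_i$, we bound these terms by

$$k^{-\omega}\Lambda^{k-\omega}\sum_{p\ge1}p^\omega(CK_0)^p\Lambda^{-(p-\omega-2)_+}.$$

For $\Lambda_0\ge2CK_0$ this yields $Y_k\le C_1(X_k+k^{-\omega}\Lambda^{k-\omega})$.

**Step 2: Closing the induction.** Let $\mu:=\max_TX_k(T)k^\omega\Lambda(T)^{\omega-k}$, which is finite since $u$ is smooth. As $k\ge2\omega$,

$$k\int_0^T\Lambda(s)^{2(k-\omega)}\,ds\le\lambda^{-1}\Lambda(T)^{2(k-\omega)} .$$

Proposition 4.1 and Step 1 give

$$\mu^2\le C\big(4^\omega C_h^2/\Lambda_0\big)^k+C_2\lambda^{-1}(\mu^2+1).$$

Take $\lambda\geq4C_2$, and take $\Lambda_0$ so large that the first term is at most $1/2$ for all $k\ge1$. Then $\mu\le1$, which proves (5.4).

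By (5.4) and Lemma 3.4, $E_w(T_1)$ grows at most geometrically in $w$. A derivative $\partial_y^\alpha\partial_x^m$ of order $l$ has weight at most $2l$ and normalization $l!$. Hence $|\partial_y^\alpha\partial_x^mu|\le C_3^{l+1}l!$ on $Q_{T_1}$ for some $C_3$. ∎

## 6 Proofs of the main results

We first note uniqueness. Let $u,\tilde u$ be $C^1$ solutions with the same data, and let (D) hold along $u$. The difference takes values in $\ker B$ on the boundary. It solves the linear system with coefficients $A_i(t,\mathbf x,u)$ and right-hand side $O(|u-\tilde u|)$. The $L^2$ energy estimate and Gronwall's lemma give $u=\tilde u$.

### 6.1 Proof of Theorem 2.2

(a) Use analytic space-time coordinates $\zeta$ centred at $p$, and put $\psi:=d\varphi(p)\zeta+C|\zeta|^2$. For large $C$ we have $\varphi\le\psi-|\zeta|^2$ near $p$.

If $p$ is a boundary point, let $x$ be an analytic defining function of the domain. By assumption, $\psi$ and $x$ can be completed to analytic coordinates $(\psi,y_1,\dots,y_{d-1},x)$ vanishing at $p$. At an interior point we complete $\psi$ alone. Put $y_0:=\psi+\delta/2$ and $T_1:=\delta$.

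For small $r$ and $\delta$, Lemma 3.1, applied to $q_0$ as a function of $y$, shows that Assumption 3.2 holds. On $\overline{Q_0}$ we have $\psi\le-\delta/2$. On the rest of $\Sigma$ we have $\psi\le\delta/2$ and $|\zeta|\ge cr$ for some $c>0$. If $\delta<c^2r^2$, then $\varphi<0$ on $\Sigma$. Proposition 5.4 shows that $u$ is analytic at $p$.

(b) The Cauchy–Kovalevskaya theorem gives an analytic solution $\tilde u$ of the differential equation near $\{0\}\times\overline\Omega$ with $\tilde u(0)=u_0$. It has the same Taylor series in $t$ as $u$. So the analytic function $B\tilde u-g$ vanishes for small $t$, and $u=\tilde u$ there by uniqueness.

Let $T'>0$ be maximal such that $u$ is analytic on $[0,T')\times\overline\Omega$. If $T'<T$, then (a) with $\varphi=t-T'$ applies at every point of the compact set $\{T'\}\times\overline\Omega$. This contradicts maximality. ∎

### 6.2 Proof of Theorem 2.3

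We use the classical noncharacteristic existence theorem ([9]; see also [21] and [3, Ch. 11]):

*Suppose that, in addition to (D), $A_\nu$ is invertible and positive definite on $\ker B$. Then compatible smooth data yield a smooth solution on some time interval.*

**Step 1: An a priori bound.** Let $\mathcal K\subset\mathcal O$ be compact and $\eta>0$. We claim that there is $\delta>0$ with the following property. Let $u$ be a smooth solution on $[t_0-\eta,t_1]\times\overline\Omega$, with $t_0\le t_1\le t_0+\delta$ and graph in $\mathcal K$. Then every $C^k$ norm of $u$ is bounded, independently of $t_1$, in terms of its $C^2$ norm and of its derivatives for $t\le t_0$.

Cover the relevant part of $\mathbb R\times\Gamma$ by finitely many charts as in Section 3.1, flattening $\Gamma$ in the space variables only. Let $r$ be small. Consider a point $p=(t_p,\mathbf x_p)$ with $t_0\le t_p\le t_1$ whose normal coordinate is at most $r/2$. Centre the tangential space coordinates at $\mathbf x_p$ and put, in chart coordinates,

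$$y_0:=t-t_0+|\mathbf x-\mathbf x_p|^2,\qquad T_1:=t_p-t_0 .$$

For small $r$, the new coefficient $a_0$ is uniformly positive definite. Choose $r$ and $\delta\le r^2/4$ with $\delta+dr^2\le\eta$. Then $p\in\overline{Q_{T_1}}\subset\{t_0-\eta\le t\le t_p\}$ and $\Sigma\subset\{t\le t_0\}$.

Apply Lemma 3.1 to the boundary matrix as a function of $(y,w)$, $w\in\mathcal N$. With $\zeta(y):=(y,u(y,0))$, the matrices $M_i:=\sum_\mu\mathbf M_\mu(\zeta)\,\partial_i\zeta_\mu$ satisfy Assumption 3.2. The constant $K$ is controlled by the $C^2$ norm of $u$. Proposition 5.2 and Lemma 3.4 now bound all derivatives at $p$, uniformly in $p$.

The remaining points are treated in the same way with interior cubes of a fixed smaller size, after decreasing $\delta$.

**Step 2: Existence.** We use a noncharacteristic regularization as in [21]. By Borel's lemma there is a smooth $u_a$ on $[-\eta,\eta]\times\overline\Omega$, with $\eta$ small, whose Taylor series at $t=0$ is the formal solution. After a correction that is flat at $t=0$, it satisfies $Bu_a=g$. Its residual $\mathsf e$ in the differential equation is flat at $t=0$. Extend $\nu$ smoothly to $\overline\Omega$ and consider

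$$A_0\partial_tu+\sum_iA_i\partial_iu+\varepsilon\,\nu\cdot\nabla(u-u_a)=F+\mathbf 1_{t<0}\,\mathsf e,\qquad Bu=g .$$

The function $u_a$ solves this problem for $t\le0$, and $u_0$ is compatible with it.

Let $\mathcal K$ be a compact neighbourhood of the graph of $u_a$. At the boundary states near $\mathcal K$, the negative eigenvalues of $A_\nu$ stay away from zero. So for small $\varepsilon>0$ the new boundary matrix $A_\nu+\varepsilon I$ satisfies (D), is invertible, and is positive definite on $\ker B$. The classical theorem gives a smooth solution $u_\varepsilon$ extending $u_a|_{t\le0}$. The bounds of Step 1 hold for it uniformly in $\varepsilon$.

Suppose that up to a time $t_1\le\delta$ the graph of $u_\varepsilon$ lies in $\mathcal K$ and $\|u_\varepsilon\|_{C^2}\le\|u_a\|_{C^2}+1$. Step 1 bounds the $C^3$ norm independently of $\varepsilon$ and $t_1$. Hence both conditions hold with a strict margin if $t_1\le T_0$, for some $T_0>0$ independent of $\varepsilon$. Step 1 also bounds all higher derivatives, so the classical theorem can be restarted at the end of any such interval.

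Thus $u_\varepsilon$ exists on $[0,T_0]$ and is bounded in every $C^k$ uniformly in $\varepsilon$. A subsequence converges to a smooth solution of (1.1).

**Step 3: Continuation.** Suppose that $T^*<\infty$, that the graph of $u$ lies in a compact subset of $\mathcal O$, and that the $C^2$ norm is bounded. Apply Step 1 with $\eta<T^*/2$ and $t_0$ close to $T^*$. It shows that $u$ extends smoothly to $t=T^*$. Then $u(T^*)$ is compatible, and Step 2 continues the solution, a contradiction. ∎

### 6.3 Proofs of Corollaries 2.4 and 2.5

By uniqueness, a $C^2$ solution on $[0,T]$ agrees with the maximal smooth solution. The continuation criterion gives $T^*>T$, and Theorem 2.2(b) proves Corollary 2.4.

Dividing the first equation of (2.1) by $\rho c^2$ gives a symmetric system with $A_0=\operatorname{diag}((\rho c^2)^{-1},\rho I,1)$. For $\xi=(\dot p,\dot v,\dot{\mathsf s})$ and $v\cdot\nu=g$,

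$$\langle A_\nu\xi,\xi\rangle=g\langle A_0\xi,\xi\rangle+2\dot p\,\dot v\cdot\nu .$$

This is nonnegative on $\{\dot v\cdot\nu=0\}$. The eigenvalues of $A_0^{-1}A_\nu$ are $g$ and $g\pm c$, so exactly one is negative when $0\le g<c$. Hence (D) holds, which proves Corollary 2.5. ∎

## A Postponed proofs

### A.1 The boundary matrix

*Proof of Lemma 3.1.* The number of negative eigenvalues of $\mathbf q\in\mathfrak Q$ equals $\operatorname{codim}\mathcal N$. By compactness they are at most $-c<0$. Hence, with $|\mathbf q|:=(\mathbf q^2)^{1/2}$,

$$\langle|\mathbf q|\xi,\xi\rangle\le\langle\mathbf q\xi,\xi\rangle+2c^{-1}|\mathbf q\xi|^2 .$$

Write $\xi=\xi_++\xi_-$ according to the nonnegative and the negative spectrum. The map $\eta\mapsto\eta_+$ is injective on $\mathcal N$, and so it is onto the nonnegative spectral subspace. Choose $\eta\in\mathcal N$ with $\eta_+=\xi_+$. Then $\langle|\mathbf q|\eta_-,\eta_-\rangle\le\langle\mathbf q\xi_+,\xi_+\rangle$, and therefore

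$$c|P^\perp\xi|^2\le c|\xi_--\eta_-|^2\le2\langle|\mathbf q|\xi,\xi\rangle .$$

Also $\langle\mathbf qP\xi,P\xi\rangle\le2\langle|\mathbf q|\xi,\xi\rangle+C|P^\perp\xi|^2$. These bounds prove the first inequality.

For the splitting, put $\mathbf s:=(\mathbf b+\varepsilon I)^{1/2}$ with $0<\varepsilon\le1$. Glaeser's inequality for nonnegative $C^2$ functions gives $|\langle(\partial\mathbf b)\xi,\xi\rangle|\le C|\xi||\mathbf s\xi|$ on $O'$.

At a given point, use an orthonormal eigenbasis of $\mathbf s$ with eigenvalues $s_a$. Polarization gives $|(\partial\mathbf b)_{ab}|\le C(s_a+s_b)$. Since $(\partial\mathbf b)_{ab}=(s_a+s_b)(\partial\mathbf s)_{ab}$, the matrix $\partial\mathbf s$ is bounded, as in [19].

Let $\mathbf X$ be a second derivative of $\mathbf s$. Differentiating $\mathbf s^2=\mathbf b+\varepsilon I$ twice shows that $\mathbf{Xs}+\mathbf{sX}$ is bounded. As $(\mathbf{Xs})_{ab}=\frac{s_b}{s_a+s_b}(\mathbf{Xs}+\mathbf{sX})_{ab}$, the product $\mathbf{Xs}$ is bounded too.

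Hence $(\partial_\mu\mathbf s)\mathbf s$ is bounded in $W^{1,\infty}(O')$ uniformly in $\varepsilon$. A locally uniform limit $\mathbf M_\mu'$ as $\varepsilon\to0$ satisfies $\partial_\mu\mathbf b=\mathbf M_\mu'+\mathbf M_\mu'^T$ and $|\mathbf M'_\mu\xi|^2\le C\langle\mathbf b\xi,\xi\rangle$. Since $|P^\perp\xi|^2\le\langle\mathbf b\xi,\xi\rangle$, the matrices

$$\mathbf M_\mu:=\mathbf M_\mu'+(I-\tfrac12P^\perp)(\partial_\mu\mathbf q)P^\perp$$

have all the required properties. ∎

### A.2 Trace and interpolation inequalities

*Proof of Lemma 3.3.* Inequality (3.6) is the standard interpolation inequality on an interval.

For the other two, freeze all variables except $x$ and the variable $y$ of $Z$. Extend $V$ to $y\in\mathbb R$ by an operator that is bounded on $L^2$ and $H^2$, and extend $\Psi$ by zero. Integration by parts in $y$ gives, for every $x_0\in[0,r]$,

$$\|ZV(\cdot,x_0)\|_{L^2(\mathbb R)}^2\le(r^{-1}\|V\|+2\|\partial_xV\|)\,\|Z^2V\| .\tag{A.1}$$

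This implies (3.7).

For (3.8), let $f,g$ be components of $V$. Since $\Psi$ does not depend on $x$, it suffices to bound $\int_0^r\partial_xZf\cdot Zg\,dx$ in $L^1(\mathbb R)$. Let $f=\sum_{a\ge0}f_a$ and $g=\sum_{b\ge0}g_b$ be Littlewood–Paley decompositions in $y$.

A term with $b\ge a-2$ has $L^1$ norm at most $C2^{a-b}\|\partial_xf_a\|(\|g_b\|+\|Z^2g_b\|)$. These terms are summable by the Cauchy–Schwarz inequality.

For $b\le a-3$ we integrate by parts in $x$. The resulting integrals are estimated in the same way, with $f$ and $g$ interchanged. The boundary terms are the paraproducts $\sum_{b\le a-3}Zf_a\,Zg_b$ at $x=0$ and $x=r$. By the Coifman–Meyer theorem ([5]; see [17, Ch. 2]), this paraproduct is bounded from $L^2\times L^2$ to $L^1$. Now (A.1) completes the proof. ∎

*Proof of Lemma 3.4.* The derivatives of $z$ are harmless. The Sobolev embedding and Hardy's inequality in $t$ give

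$$\sup_{Q_T}|V|\le C\sum_{|\kappa|\le\sigma_0}\|\partial_z^\kappa V\|_T,\qquad\sigma_0:=d+2 .$$

Let $\gamma=(\alpha,j,m)$ have weight $w$. If $j\ge2\sigma_0$, take $V=D^\gamma u$. If $j<2\sigma_0$, take $V=\partial_y^\alpha\partial_x^{j+m}u$, which dominates $D^\gamma u$.

In either case, $\partial_z^\kappa V$ is a sum of boundedly many terms $c\,D^{\gamma'}u$ with $|c|\le Cw^{\sigma_0}$ and $\langle\gamma'\rangle\le w+4\sigma_0$. The length and the $e_c$-component of $\gamma'$ differ from those of $\gamma$ by bounded amounts. So $N_{\gamma'}/N_\gamma$ is bounded by a constant times a fixed power of $w$, and (3.9) gives the claim. ∎

*Proof of Lemma 5.1.* Extend $u$ by reflections of high order across all faces of $Q_s$ except $x=0$, and multiply by a cutoff. This gives a compactly supported $v$ on $\mathbb R^d\times[0,\infty)$ with

$$\|v\|_{C^2}\le C_k,\qquad\sum_{\langle\gamma\rangle\le k}\|D^\gamma v\|_{L^2}\le C_kS_k(s).$$

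Indeed, the reflections in $y$ commute with the weights, and near $x=r$ the norm is equivalent to that of $H^k$.

We argue componentwise. For $2\le w\le k$ put

$$p_w:=\frac{2(k-2)}{w-2},\qquad\Theta_w:=1+\max_{\langle\gamma\rangle=w}\|D^\gamma v\|_{L^{p_w}} .$$

Let $\gamma=(\alpha,j,m)$ have weight $2<w<k$, and write $p=p_w$. If $\alpha_i\ge1$, integration by parts in $y_i$ gives

$$\int|D^\gamma v|^p\le C_k\int|D^\gamma v|^{p-2}\,|D^{\gamma-e_i}v|\,|D^{\gamma+e_i}v| .$$

If $j\ge1$, integration by parts in $x$ produces no boundary term and gives

$$\int|D^\gamma v|^p\le C_k\int|D^\gamma v|^{p-2}\,|D^{\gamma-e_c}v|\,\big(|D^{\gamma+e_c}v|+|D^{\gamma-e_c+e_x}v|\big).$$

In both cases, Hölder's inequality yields $\|D^\gamma v\|_{L^p}^2\le C_k\Theta_{w-1}\Theta_{w+1}$.

Otherwise $D^\gamma=\partial_x^m$, and $w=2m$ satisfies $4\le w\le k-2$. Extend $\partial_x^{m-1}v$ across $x=0$ by a second-order reflection and integrate by parts. This gives $\|D^\gamma v\|_{L^p}^2\le C_k\Theta_{w-2}\Theta_{w+2}$.

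Thus for each $2<w<k$ there is $h\in\{1,2\}$ with $\Theta_w^2\le C_k\Theta_{w-h}\Theta_{w+h}$. For large $c=c(k)$, the function

$$w\mapsto\log\Theta_w-\frac{w-2}{k-2}\log\Theta_k-c(w-2)(k-w)$$

therefore cannot attain its maximum at an interior index. Since $\Theta_2\le C_k$ and $\Theta_k\le C_kS_k(s)$, the claim follows. ∎
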